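# An index theorem for compact Lorentzian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an analog of the Atiyah–Singer index theorem for Dirac operators on closed Lorentzian manifolds. Ellipticity is replaced by a dichotomy for the transport of polarizations along light rays. This condition is necessary and sufficient for the Fredholm property whenever the non-closed light rays are dense, and the index is a characteristic number of the bundle of decaying polarizations. With Feynman's iε-prescription, the spinorial Dirac operator of every closed even-dimensional spacetime is Fredholm with the classical index. We also compute the index on compact spacetimes with spacelike boundary, for pseudodifferential boundary conditions satisfying the dichotomy. No causality assumption is made.

## 1. Introduction

The theorem of Atiyah and Singer [AS68] expresses the index of an elliptic operator on a closed manifold as a characteristic number of its symbol. The theorem of Atiyah, Patodi and Singer [APS75] does the same for Dirac operators on manifolds with boundary, up to a spectral correction. In both cases ellipticity is what makes the operator Fredholm.

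The Dirac operator of a Lorentzian manifold is hyperbolic. Bär and Strohmaier [BS19] discovered that it is nevertheless Fredholm between two compact Cauchy hypersurfaces if APS boundary conditions are imposed, and that the APS formula holds. There are now local [BS20], noncompact [Br20], infinite-time [SW22, Am26] and equivariant [IR26] versions. Bär and Hannes [BH18] asked which other boundary conditions can be used and what the index then is. They treated small and compact graph deformations of the APS conditions; see also [Ha22, Ro25]. All this work relies on global hyperbolicity. A closed Lorentzian manifold always contains closed timelike curves, and [BS19, BH18, BS20] express the view that the Atiyah–Singer theorem has no Lorentzian counterpart.

We show that it has one. We work in the finite-energy space of [BS19, BH18] and allow arbitrary terms of order zero. A Dirac operator $P$ transports polarization vectors along light rays. We call $P$ *dichotomic* if neither this transport equation nor its dual has a nonzero bounded solution. The polarizations which decay in the future then form a vector bundle $U$ over the bundle $\mathcal S$ of spatial directions. On a closed manifold $M$, we prove that $P$ is Fredholm and that

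$$
\operatorname{ind}P=\int_{\mathcal S}\operatorname{ch}(U)\wedge\pi^*\mathrm{Td}(TM\otimes\mathbb C),
$$

see Theorem 5.1. The hypothesis is sharp: it holds if and only if $P+i\mu$ is Fredholm for all real $\mu$. If the non-closed light rays are dense, it holds if and only if $P$ itself is Fredholm (Theorem 5.2).

As in van Erp's theorem for contact manifolds [vE10], the lower order terms matter. The spinorial Dirac operator twisted by a metric connection is never dichotomic on a closed manifold. However, an arbitrarily small Feynman iε-term makes it so, for *every* Lorentzian metric, and in even dimensions the index is then $\int_M\hat{\mathrm A}\wedge\operatorname{ch}(E)$ (Corollary 6.1). For differential operators, the familiar role of the parity of the dimension is reversed. The index vanishes in even dimensions, while every closed Lorentzian spin manifold of odd dimension at least three carries twisted Dirac operators of nonzero index (Corollary 6.2).

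Theorem 5.1 also covers compact manifolds with spacelike boundary, where light rays are reflected according to the boundary condition. For every dichotomic pseudodifferential boundary problem on an even-dimensional spin manifold it gives an index formula of APS type. This answers the index question of [BH18] for these conditions and removes global hyperbolicity. We prove necessity of the dichotomy only for closed manifolds.

The proof uses several classical ideas. The energy estimate is a microlocal form of the symmetrizer method of Friedrichs [Fr58] and Kreiss [Kr70]. It is related to the escape function estimates of [FS11, Va13]. The transport equation is Dencker's [De82], and the passage from bounded solutions to dichotomies and quadratic Lyapunov functions goes back to [SS74, Le80]. Dichotomies are known to govern the essential spectrum of weighted shift operators [AL94] and of advective equations [Sh06]. We compute the index by a vanishing viscosity limit; compare [SF05] and the continuous Wick rotation in [Am26].

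Section 2 describes the operators and their domains. In Section 3 we turn the dichotomy into a symmetrizer. Section 4 treats the elliptic problems that arise from the viscosity term. The index theorem and its converse are proved in Section 5, and Section 6 contains applications.

## 2. Dirac operators on compact Lorentzian manifolds

### 2.1. The geometric setting

Throughout, $M$ is a compact time-oriented Lorentzian manifold of dimension $n+1\ge2$ whose boundary is spacelike or empty. We write $\partial M=\Sigma_0\sqcup\Sigma_1$, where future-directed timelike vectors point inward along $\Sigma_0$ and outward along $\Sigma_1$. Fix a collar on which the metric is $-dt^2+g_t$, and a future-directed unit timelike vector field $e_0$ which equals $\partial_t$ on the collar.

Put $\mathcal H=e_0^\perp$. Covectors are written $\xi=(\tau,\eta)$ with $\tau=\xi(e_0)$ and $\eta=\xi|_{\mathcal H}$. Let $\pi:\mathcal S\to M$ be the unit sphere bundle of $\mathcal H^*$. Over $\partial M$ it is the unit cotangent bundle of $\partial M$.

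The set $\{\eta\neq0\}\subset T^*M$ is the product of the half plane $\{(\tau,\rho):\rho=|\eta|>0\}$ with $\mathcal S$. We orient $\mathcal S$ so that $d\tau\wedge d\rho$, followed by the orientation of $\mathcal S$, gives the orientation $(\sum d\xi_k\wedge dx_k)^{n+1}$.

### 2.2. Dirac operators

Let $V\to M$ be a Hermitian vector bundle. Let $a:\mathcal H^*\to\operatorname{End}V$ be linear with $a(\eta)^*=a(\eta)$ and $a(\eta)^2=|\eta|^2$. By a *Dirac operator* we mean a sum $P=P^d+Z$ of the following kind. The operator $P^d$ is differential, of first order, with principal symbol $ip$, where

$$
p(\xi)=\tau-a(\eta).
$$

The operator $Z$ is a classical pseudodifferential operator of order zero whose kernel has compact support in the interior. We shrink the collar so that it is disjoint from this support.

Every differential operator of Dirac type takes this form after composition with a bundle isomorphism and a suitable choice of Hermitian metric. The operator $P':=-P^*$ is again a Dirac operator, and

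$$
(Pu,v)-(u,P^*v)=(u,v)_{\Sigma_1}-(u,v)_{\Sigma_0}. \tag{1}
$$

The main example is the following. Let $M$ be spin and let $D$ be the spinorial Dirac operator twisted by a Hermitian bundle $E$ with a connection $\nabla^E$, not necessarily metric. We use the conventions of [BH18]. Put $V=S^RM\otimes E$ if $n$ is odd and $V=SM\otimes E$ if $n$ is even, and set

$$
P^E=\gamma(\nu)D,\qquad \nu=-e_0 .
$$

Over $\Sigma_j$, the map $a$ is the symbol of the induced Dirac operator $A_j$. If $\nabla^E$ is metric, then $P^E$ is formally skew-adjoint.

### 2.3. Boundary conditions

A *boundary condition* is a subspace $B=B_0\oplus B_1$, where $B_j\subset L^2(\Sigma_j,V)$ is the range of a classical pseudodifferential orthogonal projection. The principal symbol of the projection $\pi_B$ has as its range a subbundle $\beta\subset\pi^*V$ over $\partial M$. We also use $\hat B=B_0^\perp\oplus B_1$ and its symbol bundle $\hat\beta$.

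The finite-energy space $FE$ is the completion of $C^\infty(M,V)$ in the norm $(\|u\|^2+\|Pu\|^2)^{1/2}$. By (1) with a cutoff function, restriction to the boundary is a bounded map $FE\to L^2(\partial M,V)$. Let $FE_B\subset FE$ and $H^1_B\subset H^1(M,V)$ be the subspaces defined by $u|_{\partial M}\in B$. We study

$$
P_B:FE_B\to L^2(M,V).
$$

If $M$ is closed, there is no boundary condition and $FE_B=FE$.

### 2.4. Tangential operators

Choose a metric connection $\nabla$ on $V$ and trivialize $V$ along the collar, so that $\nabla_{e_0}=\partial_t$ there. We use two kinds of operators.

- A *tangential* operator is a smooth family, parametrized by $t$, of classical pseudodifferential operators on $\partial M$ which vanishes near the inner end of the collar.
- An *interior* operator is a classical pseudodifferential operator on $M$ whose kernel has compact support in the interior and whose wave front set avoids $\{\eta=0\}$.

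The product of a tangential and an interior operator, in either order, is an interior operator, and the usual symbol calculus applies [Hö85, Thm. 18.1.35]. Let $\mathcal A^m$ be the space of sums of a tangential and an interior operator of order $m$.

Fix two cutoff functions with values in $[0,1]$. The first, $\phi(t)$, is supported in the collar and equals $1$ near $\partial M$. The second, $\chi(\xi)$, is homogeneous of degree $0$, equals $1$ for $|\tau|\le2|\eta|$ and vanishes for $|\tau|\geq3|\eta|$. Put $\kappa=\phi+(1-\phi)\chi$.

For a Hermitian endomorphism $b$ of $\pi^*V$, let $\operatorname{Op}_m(b)\in\mathcal A^m$ be the sum of a self-adjoint tangential operator with symbol $\phi|\eta|^mb$ and a self-adjoint interior operator with symbol $(1-\phi)\chi|\eta|^mb$, depending linearly on $b$. If $b_1$ and $b_2$ commute and $b_1b_2\ge0$, then

$$
\operatorname{Re}(\operatorname{Op}_1(b_2)u,\operatorname{Op}_0(b_1)u)\ge-C\|u\|^2 . \tag{2}
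$$

Indeed, the tangential and the interior part of the product have the nonnegative symbols $\phi^2|\eta|b_1b_2$ and $(\kappa^2-\phi^2)|\eta|b_1b_2$. The sharp Gårding inequality applies to each.

Let $\mathcal Q$ be the class of operators $Q=\nabla_{e_0}+Q_{\mathcal H}+T+Z$. Here $Q_{\mathcal H}$ is a first order differential operator which differentiates only along $\mathcal H$, $T\in\mathcal A^1$, and $Z$ is as above. This class contains $P$, is invariant under $Q\mapsto-Q^*$, and its members satisfy (1).

**Lemma 2.1.** *Let $Q\in\mathcal Q$. Let $u,f\in L^2$ satisfy $(u,Q^*v)=(f,v)$ for all $v\in H^1_{B^\perp}$. Then there are $u_k\in H^1_B$ with $u_k\to u$ and $Qu_k\to f$ in $L^2$.*

*Proof.* Commutators of $Q$ with cutoff functions are bounded on $L^2$. So we may assume that $u$ is supported either in the collar, or away from $\partial M$ and the tangential part of $T$. In the second case the claim is Friedrichs' lemma.

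In the first case, $\partial_tu\in L^2(dt;H^{-1}(\partial M))$ near the boundary. Thus $u$ has a boundary value in $H^{-1}$, and by hypothesis $\pi_{B^\perp}$ annihilates it. Let $m_\varepsilon$ be a Friedrichs mollifier on $\partial M$ and put

$$
M_\varepsilon=\pi_Bm_\varepsilon\pi_B+\pi_{B^\perp}m_\varepsilon\pi_{B^\perp}.
$$

Let $M_\varepsilon$ act slice by slice on the support of $u$, and patch it with the identity further inside. This is a bounded family of order zero which is scalar modulo order $-1$. Hence $[Q,M_\varepsilon]$ is uniformly bounded on $L^2$. It tends to zero on $H^1$, and therefore strongly on $L^2$. So $M_\varepsilon u\to u$ and $QM_\varepsilon u\to f$.

Finally, $M_\varepsilon u$ is smooth in the tangential directions, its $t$-derivative is in $L^2$ by the equation, and it satisfies the boundary condition. ∎

In particular, $H^1_B$ is dense in $FE_B$, and the Hilbert space adjoint of $P_B$ is $-P'_{B^\perp}$.

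## 3. Polarizations along light rays

### 3.1. The transport equation

Split $\pi^*V=L^+\oplus L^-$ into the $(\pm1)$-eigenbundles of $a$. The lightlike covectors, up to positive scaling, form the manifold $N=N^+\sqcup N^-$, where $N^\pm=\{\tau=\pm|\eta|\}\cong\mathcal S$. The kernel of $p$ is the bundle $K\to N$ which equals $L^\pm$ on $N^\pm$. Thus subbundles of $K$ are the same as $a$-invariant subbundles of $\pi^*V$. Likewise, Hermitian forms on $K$ are the same as Hermitian endomorphisms of $\pi^*V$ commuting with $a$.

On $N^\pm$ let $X$ be the vector field induced by the Hamiltonian $q=\tau\mp|\eta|$. Its orbits are the *light rays*. They project to future-directed null geodesics $x(s)$ with $\dot x-e_0\in\mathcal H$.

**Lemma 3.1.** *There is a connection $\mathcal T$ on $K$ along $X$ with the following property. Let $h$ be a Hermitian form on $K$, and let $\Phi\in\operatorname{Op}_0(h)+\mathcal A^{-1}$ be self-adjoint. Then $R=\Phi P+P^*\Phi$ lies in $\mathcal A^0$, and its principal symbol $r$ satisfies*

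$$
\langle rv,v\rangle=-X\langle hv,v\rangle\qquad\text{whenever }\mathcal Tv=0. \tag{3}
$$

*The connection is unique up to adding an imaginary function. The dual connection $\mathcal T'$ has the same property for $P'$.*

*Proof.* Since $h$ commutes with $p$, the operator $R$ has order zero. Use local unitary frames, half-densities and Weyl symbols. Near $N$ the symbols of $P$ and $\Phi$ are $ip+p_0+\cdots$ and $h+h_{-1}+\cdots$. Hence

$$
r=\tfrac12(\{h,p\}-\{p,h\})+i[h_{-1},p]+hp_0+p_0^*h, \tag{4}
$$

where $\{f,g\}=\partial_\xi f\,\partial_xg-\partial_xf\,\partial_\xi g$.

Let $\Pi$ be the projection onto $L^\pm$, so that $p=q\pm2|\eta|(1-\Pi)$. From $\Pi\,\partial\Pi\,\Pi=0$ and $[\partial h,\Pi]=-[h,\partial\Pi]$ we get

$$
\Pi\big(\{h,1-\Pi\}-\{1-\Pi,h\}\big)\Pi=-\big[h,\Pi\{\Pi,\Pi\}\Pi\big].
$$

The matrix $\{\Pi,\Pi\}$ is skew-Hermitian. So on $N^\pm$ we have

$$
\Pi r\Pi=-\Pi(Xh)\Pi+hq_0+q_0^*h,\qquad q_0=\Pi\big(p_0\mp|\eta|\{\Pi,\Pi\}\big)\Pi. \tag{5}
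$$

Thus $\mathcal T=\Pi X+q_0$ satisfies (3). As $h$ is arbitrary, (5) determines $q_0$ up to an imaginary scalar, and the local connections can be patched with a partition of unity. Passing from $P$ to $P'$ replaces $q_0$ by $-q_0^*$. ∎

The ambiguity only multiplies solutions by phases and plays no role below. Two consequences of the proof will be used in Section 6.

- Adding $Z$ to $P$ adds $\Pi\sigma(Z)\Pi$ to $\mathcal T$.
- For $P^E$, the transport is the tensor product of the untwisted transport with parallel transport in $E$, because $\Pi\,\partial_\xi p\,\Pi=\dot x\,\Pi$. The untwisted transport is isometric, by (5) with $h=1$ and $P^*=-P$.

### 3.2. Dichotomy

Above each point of $\mathcal S|_{\partial M}$ lie two points $z^\pm\in N^\pm$. Follow $X$ on $N^+$ and $-X$ on $N^-$, and pass from $z^\pm$ to $z^\mp$ on reaching the boundary. This gives curves parametrized by $s\in\mathbb R$, the *broken rays*. Consecutive breaks are separated by at least the width of the collar. If $M$ is closed, there are no breaks.

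Let $w$ be a section of $K$ along a broken ray which is $C^1$ on each closed segment. At a break it has two one-sided values $w^\pm\in L^\pm$, and we put $[w]=w^++w^-$. We call $w$ a *polarization* if $\mathcal Tw=0$ and $[w]\in\beta$ at every break. *Dual polarizations* are defined with $\mathcal T'$ and $\beta^\perp$.

**Definition 3.2.** The pair $(P,B)$ is *dichotomic* if along every broken ray all bounded polarizations and all bounded dual polarizations vanish.

A point $z\in N$ divides its broken ray into a *future half*, which starts in the direction of $X$, and a *past half*. A break at $z$ itself belongs to the future half if $z$ lies over $\Sigma_1$, and to the past half if $z$ lies over $\Sigma_0$. Let $U_z\subset K_z$ be the space of values at $z$ of bounded polarizations on the future half. Define $W_z$ in the same way with the past half.

**Definition 3.3.** A *Lyapunov form* for $(P,B)$ is a smooth nondegenerate Hermitian form $h$ on $K$ such that

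- (L1) $X\langle hv,v\rangle<0$ for every nonzero local solution of $\mathcal Tv=0$;
- (L2) $\beta$ is a maximal negative subbundle for $h$ over $\Sigma_0$, and a maximal positive one over $\Sigma_1$.

If $h$ is a Lyapunov form for $(P,B)$, then $-h^{-1}$ is one for $(P',B^\perp)$. For (L1), use a parallel frame and its dual frame. For (L2), note that $h^{-1}\beta^\perp$ is the $h$-orthogonal complement of $\beta$.

**Proposition 3.4.** *Let $(P,B)$ be dichotomic. Then $U$ and $W$ are continuous subbundles with $K=U\oplus W$, and there is a Lyapunov form which is positive on $U$ and negative on $W$.*

*Proof.* a) Call $w$ a test section if it is compactly supported along a broken ray, $C^1$ on each segment, and satisfies $[w]\in\beta^\perp$ at the breaks. There is a constant $C$, independent of the ray, such that all test sections satisfy

$$
\sup|w|\le C\sup_s\|\mathcal T'w\|_{L^2[s,s+1]}.
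$$

Otherwise there are $w_k$ with $\sup|w_k|=1$, attained at $s=0$, for which the right hand side tends to zero. By compactness of $N$ and the Arzelà–Ascoli theorem, a subsequence converges to a nonzero bounded dual polarization, which is impossible.

Applying the estimate to $e^{-\delta|s|}w$ with $C\delta<\frac12$ gives

$$
|w(z)|\le C'\|e^{-\delta|s|}\mathcal T'w\|_{L^2},
$$

where $z$ is the point with parameter $s=0$.

b) Let $v\in K_z$. By a) and the Riesz representation theorem there is a section $G$ with $\|e^{\delta|s|}G\|_{L^2}\le C'|v|$ and

$$
\int\langle G,\mathcal T'w\rangle\,ds=-\langle v,w(z)\rangle
$$

for all test sections $w$. Integration by parts shows that $G$ consists of polarizations $G_f$ and $G_p$ on the future and past halves, with

$$
G_f(z)-G_p(z)=v .
$$

The $L^2$-bound and the transport equation give $|G(s)|\le C''e^{-\delta|s|}|v|$.

The pair $(G_f,G_p)$ is the only bounded one with jump $v$, since the difference of two such pairs is a bounded polarization. Hence $K_z=U_z\oplus W_z$. Uniqueness and the uniform bound imply that $G$ depends continuously on $(z,v)$. So $U$ and $W$ are continuous subbundles.

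c) On either half put $\|G\|^2=\int|G|^2ds+\sum_{\text{breaks}}|[G]|^2$, and define

$$
\langle hv,v\rangle=\|G_f\|^2-\|G_p\|^2 .
$$

This is a continuous Hermitian form. It is positive on $U$ and negative on $W$, hence nondegenerate. If $z$ moves along a segment and $v$ is transported, then $G_f$ and $G_p$ are merely restricted or continued. Therefore

$$
X\langle hv,v\rangle=-|G_f(z)|^2-|G_p(z)|^2\le-\tfrac12|v|^2 .
$$

d) Consider a break over $\Sigma_1$ and a vector $v=v^++v^-\in L^+\oplus L^-$. Let $G^\pm$ be the sections belonging to $(z^\pm,v^\pm)$. Away from this break, $G^++G^-$ is a bounded polarization on the past halves of $z^+$ and $z^-$. Its two end values add up to

$$
[G^+_f]+[G^-_f]-v\in W .
$$

Since $[G_f^\pm]\in\beta$, this shows $\beta+W=\pi^*V$.

If $v\in\beta$, then $G^++G^-$ is a bounded polarization on the whole ray and hence vanishes. In $\langle hv^+,v^+\rangle+\langle hv^-,v^-\rangle$ everything then cancels except the terms at this break, and

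$$
\langle hv,v\rangle=|[G_f^+]|^2+|[G_f^-]|^2\ge\tfrac12|v|^2 .
$$

So $\beta$ is positive and has the negative complement $W$. Hence it is maximal positive. In the same way, over $\Sigma_0$ it is maximal negative with complement $U$.

e) Mollifying $h$ in flow boxes approximates $h$ and its derivative along $X$ uniformly. All the required properties are open, so $h$ can be taken smooth. ∎

Step d) provides a natural isomorphism over $\partial M$,

$$
U\cong\hat\beta. \tag{6}
$$

It is the orthogonal projection onto $\beta^\perp$ over $\Sigma_0$, and the projection onto $\beta$ along $W$ over $\Sigma_1$.

**Remark 3.5.** If $M$ is closed, the existence of a Lyapunov form implies the dichotomy. Along a nonzero solution, $\langle hv,v\rangle$ is strictly decreasing, with derivative at most $-c|\langle hv,v\rangle|$. So it is unbounded in at least one direction. The same applies to $-h^{-1}$ and dual solutions.

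## 4. Elliptic comparison problems

The material of this section is in essence known; compare [SaSt02]. We include proofs because our operators have tangential parts.

A *triple* $(V,Y,B)$ consists of a Hermitian bundle $V\to M$, a smooth subbundle $Y\subset\pi^*V$ and a boundary condition $B$. We require that the orthogonal projection $Y\to\hat\beta$ is an isomorphism over $\partial M$. Equivalently, $\beta$ is complementary to $Y$ over $\Sigma_0$ and to $Y^\perp$ over $\Sigma_1$. Put $J=\pi_Y-\pi_{Y^\perp}$.

**Lemma 4.1.** *Let $(V,Y,B)$ be a triple, and let $Q\in\mathcal Q$ have invertible principal symbol. Assume that near $\partial M$ this symbol is $i\tau+ib+c|\eta|J$, where $c>0$ and $b(x,\eta)$ is Hermitian and commutes with $J$. Then $Q:H^1_B\to L^2$ is Fredholm, and its adjoint is $Q^*$ on $H^1_{B^\perp}$.*

*Proof.* The operator $-Q^*$ satisfies the same assumptions for $(V,Y^\perp,B^\perp)$. By Lemma 2.1 and Rellich's theorem, it suffices to prove

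$$
\|u\|_{H^1}\le C(\|Qu\|+\|u\|),\qquad u\in H^1_B .
$$

This estimate can be localized.

For $u$ supported in the interior, split $u$ by a scalar interior operator whose symbol is $1$ outside a small conic neighborhood of $\{\eta=0\}$. On the first piece $Q$ acts as an elliptic pseudodifferential operator. On the second, $\nabla_{e_0}$ dominates the other terms of $Q$.

Near the boundary write $Q=\partial_t+Q_1(t)$. Put $h=\pi_Y-\Lambda\pi_{Y^\perp}$ near $\Sigma_0$ and $h=\Lambda\pi_Y-\pi_{Y^\perp}$ near $\Sigma_1$. For large $\Lambda$, the form $h$ is negative on $\beta$ over $\Sigma_0$ and positive on $\beta$ over $\Sigma_1$. With $\Phi=\operatorname{Op}_1(h)$, formula (1) gives

$$
2\operatorname{Re}(Qu,\Phi u)=((\Phi Q+Q^*\Phi)u,u)+(\Phi u,u)_{\Sigma_1}-(\Phi u,u)_{\Sigma_0}.
$$

Here $\Phi Q+Q^*\Phi$ is tangential with the positive symbol $2c|\eta|^2|h|$. By Gårding's inequality the boundary terms are at least $-C\|u\|^2_{H^{-1}(\partial M)}$, and $\|u\|_{H^{-1}(\partial M)}\le C(\|Qu\|+\|u\|)$. This bounds the tangential derivatives of $u$. The equation then bounds $\partial_tu$. ∎

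Let $I(V,Y,B)$ be the index of $\nabla_{e_0}+\operatorname{Op}_1(J)$ on $H^1_B$. It is additive under direct sums. It is invariant under continuous deformations of the triple, because it equals the index of

$$
u\mapsto(Qu,\pi_{B^\perp}u|_{\partial M})\in L^2\oplus\pi_{B^\perp}H^{1/2}.
$$

The *trivial triples* are $Y=\pi^*V$ with $\hat B=L^2$, and $Y=0$ with $\hat B=0$. They have index zero. Indeed, after adding a large constant of the appropriate sign, the operator and its adjoint are injective by (1) and the sharp Gårding inequality.

**Lemma 4.2.** *If $M$ is closed, then $I(V,Y)=\int_{\mathcal S}\operatorname{ch}(Y)\wedge\pi^*\mathrm{Td}(TM\otimes\mathbb C)$.*

*Proof.* The symbol is homotopic to $i\tau+|\eta|J$. Divide it by the scalar $i\tau-|\eta|$, which is homotopic to a constant. The result is the identity on $Y^\perp$ and $(i\tau+\rho)/(i\tau-\rho)$ on $Y$. It equals the identity at $\eta=0$.

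The symbol class is therefore the product of $[Y]$ with a generator of the K-theory of the half plane, extended by zero from $\{\eta\ne0\}$ to $T^*M$. The Atiyah–Singer formula [AS68] gives the claim up to the sign of this generator. The sign is $+$, as one sees from the twisted Cauchy–Riemann operator $\partial_t-i\partial_y$ on a torus. ∎

**Lemma 4.3.** *Let $(V,Y,B)$ and $(V^\circ,Y^\circ,B^\circ)$ be triples, and let $\theta:Y\to Y^\circ$ be an isomorphism over $\mathcal S$. Let $\Theta_j:\hat B_j\to\hat B_j^\circ$ be pseudodifferential operators of order zero whose symbol is the induced isomorphism $\hat\beta\to\hat\beta^\circ$. Then the $\Theta_j$ are Fredholm and*

$$
I(V,Y,B)-I(V^\circ,Y^\circ,B^\circ)=\operatorname{ind}\Theta_1-\operatorname{ind}\Theta_0 .
$$

*Proof.* Quantizing the inverse symbol gives a parametrix for $\Theta_j$. So $\Theta_j$ is Fredholm, and its kernel and cokernel consist of smooth sections. Replace $\hat B_j$ by the orthogonal complement of the kernel, and $\hat B_j^\circ$ by the range. Both sides of the formula change by the same amount, so we may assume that $\Theta$ is invertible.

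Over $\partial M$, the bundle $Y$ is a graph over $\hat\beta$. After a deformation we may therefore assume $Y=\hat\beta$ and $Y^\circ=\hat\beta^\circ$ there. In $V\oplus V^\circ$ put

$$
Y_\alpha=\{(y\cos\alpha,\ \theta y\sin\alpha)\},\qquad \hat B_\alpha=\{(u\cos\alpha,\ \Theta u\sin\alpha)\},\qquad 0\le\alpha\le\tfrac\pi2 .
$$

This is a continuous family of triples. It joins the two given triples, each augmented by a trivial one. ∎

Now let $n$ be odd, $M$ spin and $\nabla^E$ metric. Let $L_S^+$ be the bundle $L^+$ for untwisted spinors. The APS condition is

$$
B^E=L^2_{(-\infty,0)}(A_0)\oplus L^2_{(0,\infty)}(A_1).
$$

Then $(S^RM\otimes E,\,L_S^+\otimes E,\,B^E)$ is a triple, and $i\tau+|\eta|J=i\tau+a(\eta)$ is the symbol of a Riemannian Dirac operator. By Lemma 4.1 and [APS75], the index of this triple is

$$
\mathrm{APS}(E)=\int_M\hat{\mathrm A}\wedge\operatorname{ch}(E)-\frac{\dim\ker A_0+\dim\ker A_1+\eta(A_0)-\eta(A_1)}2 .
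$$

The forms are computed from a Riemannian metric and a connection which induce the given data on $\partial M$ and have product structure near it. After transgression this is the expression in [BS19].

## 5. The index theorem

### 5.1. The Fredholm property and the index

We first describe the terms in the formula for manifolds with boundary. Let $(P,B)$ be dichotomic, $n$ odd and $M$ spin. The classes $1$ and $[L_S^+]$ restrict to a basis of the K-theory of each fiber of $\mathcal S$. By the Leray–Hirsch theorem there are vector bundles $E_\pm,F_\pm$ over $M$ and an isomorphism

$$
\theta:\ U\oplus(L_S^+\otimes E_-)\oplus\pi^*F_-\ \to\ (L_S^+\otimes E_+)\oplus\pi^*F_+ .
$$

Choose metric connections on $E_\pm$. Restrict $\theta$ to $\Sigma_j$, use (6), and quantize a smooth approximation of the resulting symbol. This gives Fredholm operators

$$
\Theta_j:\ \hat B_j\oplus\hat B_j^{E_-}\oplus L^2(\Sigma_j,F_-)\ \to\ \hat B_j^{E_+}\oplus L^2(\Sigma_j,F_+).
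$$

**Theorem 5.1.** *Let $M$ be a compact time-oriented Lorentzian manifold whose boundary is spacelike or empty. Let $(P,B)$ be dichotomic. Then $P_B:FE_B\to L^2(M,V)$ is Fredholm, and its index is given as follows.*

*(i) If $Y$ is the positive spectral bundle of any Lyapunov form, then $\operatorname{ind}P_B=I(V,Y,B)$.*

*(ii) If $M$ is closed, then*

$$
\operatorname{ind}P=\int_{\mathcal S}\operatorname{ch}(U)\wedge\pi^*\mathrm{Td}(TM\otimes\mathbb C).
$$

*(iii) If $M$ is even-dimensional and spin, then*

$$
\operatorname{ind}P_B=\mathrm{APS}(E_+)-\mathrm{APS}(E_-)+\operatorname{ind}\Theta_1-\operatorname{ind}\Theta_0 .
$$

*Proof.* Let $h$ be a Lyapunov form; one exists by Proposition 3.4. By (L2), $(V,Y,B)$ is a triple. The involution $J=\operatorname{sgn}h$ commutes with $a$. Put

$$
T=\operatorname{Op}_1(J),\qquad P_\delta=P+\delta T\quad(\delta\geq0).
$$

a) *The energy identity.* Let $\Phi=\operatorname{Op}_0(h)$ and $R=\Phi P+P^*\Phi$. By (3) and (L1), the symbol $r$ is positive definite on $K$.

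Near $\partial M$ the operator $R$ is tangential. By (4), adding a self-adjoint tangential operator of order $-1$ to $\Phi$ changes $r$ by $-i[h_{-1},a]$. In this way we remove the blocks of $r$ that interchange $L^+$ and $L^-$. Then $r$ is positive definite on all of $\pi^*V$ near $\partial M$.

For $u\in H^1_B$, formula (1) gives

$$
2\operatorname{Re}(P_\delta u,\Phi u)=(Ru,u)+(\Phi u,u)_{\Sigma_1}-(\Phi u,u)_{\Sigma_0}+2\delta\operatorname{Re}(Tu,\Phi u). \tag{7}
$$

Since $hJ=|h|>0$, the last term is at least $-C\delta\|u\|^2$ by (2).

b) *Claim: let $\delta_k\geq0$ tend to $0$, and let $u_k\in H^1_B$ tend weakly to $0$ in $L^2$. If $\|P_{\delta_k}u_k\|\to0$, then $\|u_k\|\to0$.*

Near the boundary, $u_k$ is bounded in $L^2(dt;L^2)$ and $\partial_tu_k$ is bounded in $L^2(dt;H^{-1})$. By compactness, $u_k\to0$ there in $C^0(H^{-2})$ and in $L^2(dt;H^{-1/2})$. By (L2) and Gårding's inequality on $\partial M$, the boundary terms in (7) are at least $-C\|u_k\|^2_{H^{-2}(\partial M)}$. Hence

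$$
\limsup\,(Ru_k,u_k)\le0 . \tag{8}
$$

Write $1=\psi_1^2+\psi_2^2$. Here $\psi_1=\psi_1(t)$ equals $1$ near $\partial M$ and is supported where $R$ is tangential with positive symbol. The commutators $[R,\psi_i]$ are compact, so

$$
(Ru_k,u_k)=\sum_{i=1}^2(R\psi_iu_k,\psi_iu_k)+o(1).
$$

By the tangential Gårding inequality, the first summand is at least $c\|\psi_1u_k\|^2-o(1)$.

Put $w_k=\psi_2u_k$. Then $Pw_k\to0$ in $H^{-1}$, because $\psi_2T:L^2\to H^{-1}$ is bounded and $\delta_k\to0$. Let $\Xi$ be a scalar interior operator of order zero which is microlocally the identity near $N$ over the support of $\psi_2$. Since $P$ is elliptic off $N$, we have $w_k-\Xi w_k\to0$ in $L^2$.

The operator $\Xi^*R\Xi$ is pseudodifferential, and its symbol is positive on $\ker p$ over the support of $\psi_2$. So this symbol becomes positive definite there after adding a large multiple of $p^2/(\tau^2+|\eta|^2)$. Gårding's inequality yields

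$$
(Rw_k,w_k)\ge c\|w_k\|^2-C\|Pw_k\|^2_{H^{-1}}-o(1).
$$

Altogether $(Ru_k,u_k)\ge c\|u_k\|^2-o(1)$. With (8) this proves the claim.

c) *The Fredholm property.* Take $\delta_k=0$ in b). Since $H^1_B$ is dense in $FE_B$, Weyl's criterion shows that $P_B$ has closed range and finite-dimensional kernel $\mathcal N$. The same holds for $P'_{B^\perp}$, which has the Lyapunov form $-h^{-1}$. Its kernel $\mathcal C$ is the orthogonal complement of the range of $P_B$. Thus $P_B$ is Fredholm.

d) *The regularized operator.* For $0\le\lambda\le1$ and $c>0$, the symbol

$$
i\tau-i\lambda a(\eta)+c\kappa|\eta|J
$$

is invertible at every $\xi\neq0$. Indeed, its Hermitian and skew-Hermitian parts commute. The first is invertible for $|\tau|\le2|\eta|$, and the second for $|\tau|>2|\eta|$. By Lemma 4.1 and homotopy invariance, $P_\delta:H^1_B\to L^2$ is Fredholm of index $I(V,Y,B)$ for every $\delta>0$.

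e) *The limit $\delta\to0$.* Consider

$$
\mathcal G_\delta:(H^1_B\cap\mathcal N^\perp)\oplus\mathcal C\to L^2,\qquad(u,f)\mapsto P_\delta u+f .
$$

Since $H^1_B$ is dense in $L^2$, its index is $I(V,Y,B)-\dim\mathcal N+\dim\mathcal C$.

We show that $\mathcal G_\delta$ is injective for small $\delta>0$. Otherwise there are $\delta_k\to0$ and pairs $(u_k,f_k)$ with $\|u_k\|+\|f_k\|=1$ and $P_{\delta_k}u_k=-f_k$. We may assume that $f_k\to f\in\mathcal C$ and that $u_k\to u\in\mathcal N^\perp$ weakly.

Testing against $H^1_{B^\perp}$ and using Lemma 2.1, we find $u\in FE_B$ and $Pu=-f$. Since $\mathcal C$ is orthogonal to the range, $f=0$, and hence $u=0$. Now b) gives $\|u_k\|\to0$, a contradiction.

It follows that $I(V,Y,B)\le\operatorname{ind}P_B$. Next, observe that

$$
-P_\delta^*=P'+\delta\operatorname{Op}_1(\operatorname{sgn}(-h^{-1})).
$$

So the same argument applies to the adjoint problem. By Lemma 4.1 it gives $-I(V,Y,B)\le-\operatorname{ind}P_B$. This proves (i).

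f) Take $h$ from Proposition 3.4. Then $U$ is maximal positive for $h$, so the orthogonal projection $U\to Y$ is an isomorphism. Thus (ii) follows from Lemma 4.2.

The maximal positive and the maximal negative subspaces of a nondegenerate form are contractible sets. Deforming $U$ to $Y$ and $W$ to $Y^\perp$ within them shows that the composition $U\to Y\to\hat\beta$ is homotopic to (6). Now (iii) follows from Lemma 4.3, applied to the direct sums of triples which correspond to the two sides of $\theta$. The summands $F_\pm$ are trivial triples. ∎

### 5.2. Necessity of the dichotomy

**Theorem 5.2.** *Let $M$ be closed. A Dirac operator $P$ is dichotomic if and only if $P+i\mu:FE\to L^2$ is Fredholm for every $\mu\in\mathbb R$. If the non-periodic orbits of $X$ are dense in $N$, then $P$ is dichotomic if and only if $P$ is Fredholm.*

*Proof.* Adding $i\mu$ only changes the phases of polarizations. So the dichotomy is sufficient by Theorem 5.1. Conversely, if $P+i\mu$ is Fredholm, then

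$$
\|u\|\le C\|(P+i\mu)u\|+C\|u\|_{H^{-1}}, \tag{9}
$$

with $C$ locally uniform in $\mu$.

Let $z(s)$ be an orbit of $X$ and $v\ne0$ a solution of $\mathcal Tv=0$ along it. If the orbit is not periodic, let $\varrho$ be the point mass at $0$. If it has minimal period $\ell$, let $\varrho$ be normalized Lebesgue measure on $[0,2\pi/\ell]$. In both cases

$$
\int e^{-i\mu(s-s')}\,d\varrho(\mu)=0\qquad\text{if }s\ne s'\text{ and }z(s)=z(s'). \tag{10}
$$

Assuming (9) on the support of $\varrho$, we prove

$$
\int f^2|v|^2\,ds\le C^2\int(f')^2|v|^2\,ds\qquad\text{for all }f\in C_c^\infty(\mathbb R,\mathbb R). \tag{11}
$$

a) Choose a bounded open interval containing the support of $f$, and a frame $e_1,\dots,e_n$ of $\mathcal H$ along the geodesic $x(s)$. On a thin tube, $\iota(s,y)=\exp_{x(s)}(\sum y_ke_k)$ is a local diffeomorphism. Along the axis we have $p(ds)=1$.

Let $\tilde P$ be the pullback of $P^d$ plus a bundle endomorphism which equals $\sigma(Z)(z(s))$ on the axis. Along our ray, $\tilde P$ has the same transport as $P$. Let $\tilde P^\sharp$ be a differential operator with symbol $i(\tau+a(\eta))$. Then $\tilde P\tilde P^\sharp$ is normally hyperbolic.

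We use the Gaussian beam construction [Ra82], which applies unchanged to operators with scalar principal symbol. It gives sections

$$
\phi_\lambda=e^{i\lambda\varphi}(b_0+\lambda^{-1}b_1+\cdots)
$$

for which $\tilde P\tilde P^\sharp\phi_\lambda$ vanishes to any prescribed order in $1/\lambda$. The phase is real on the axis, $d\varphi(s,0)$ represents $z(s)$, and $\operatorname{Im}\varphi\ge c|y|^2$. The value of $b_0$ at one point of the axis can be prescribed.

Put $u_\lambda=\lambda^{n/4-1}\tilde P^\sharp\phi_\lambda$, cut off in $y$. Then $\tilde Pu_\lambda\to0$ in $L^2$ and $u_\lambda\to0$ weakly. For compactly supported pseudodifferential operators $Q$ of order zero,

$$
(Qu_\lambda,u_\lambda)\to\int\langle\sigma(Q)(z(s))\,v_1,v_1\rangle\,ds .
$$

Here $v_1$ is a positive multiple of $i(\tau+a)b_0$ on the axis. It is a section of $K$, and we can arrange that it agrees with $v$ at one point.

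For $Q=\Phi\tilde P+\tilde P^*\Phi$ as in Lemma 3.1, with $\Phi$ compactly supported, the limit is zero. By (3), this says that $v_1\otimes v_1^*$ is parallel for $\mathcal T$. Hence $|v_1|=|v|$.

b) Let $\iota_*$ denote summation over preimages, and put $u_{\lambda,\mu}=\iota_*(fe^{-i\mu s}u_\lambda)$. The beam concentrates on the ray, so

$$
(P+i\mu)u_{\lambda,\mu}=\iota_*(f'e^{-i\mu s}u_\lambda)+o(1)
$$

in $L^2$, uniformly on the support of $\varrho$. Moreover,

$$
\int\|u_{\lambda,\mu}\|^2\,d\varrho(\mu)\to\int f^2|v|^2\,ds .
$$

To see this, cut $f$ into pieces of short support. Two pieces on disjoint arcs of the orbit in $N$ are asymptotically orthogonal. If two pieces lie on overlapping arcs but on different sheets of $\iota$, their inner product averages to $o(1)$ by (10). The remaining terms add up to $\|fu_\lambda\|^2$. The same holds with $f'$ in place of $f$. Squaring and averaging (9) now gives (11).

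c) If $v$ is bounded, then (11) extends to $f=e^{-\varepsilon|s|}$ and gives $1\le C\varepsilon$ for all $\varepsilon>0$. This is absurd. Applying the same argument to $P'$ proves the first assertion.

If only $P$ is known to be Fredholm, we obtain (11) with a fixed constant on all non-periodic orbits. If these are dense, (11) holds on all orbits by continuity, and we conclude as before. ∎

The density assumption cannot be omitted. On $\mathbb R^2/\mathbb Z^2$, the operator $\partial_t-\partial_y+i$ is invertible but not dichotomic.

## 6. Applications

### 6.1. The Feynman prescription

Let $f\ge0$ be a smooth function on $M$ which vanishes near $\partial M$ and is positive outside some collar. If $M$ is closed, one can take $f=1$. Let $Z_F$ be an operator of order zero as in Section 2.2 whose symbol is $\pm f$ on $N^\pm$. For constant coefficients and $f=1$, adding $\varepsilon Z_F$ moves the poles $\tau=\pm|\eta|$ of the propagator to $\pm(|\eta|+i\varepsilon)$. This is Feynman's prescription.

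**Corollary 6.1.** *Let $M$ be any compact, time-oriented, even-dimensional Lorentzian spin manifold whose boundary is spacelike or empty. Let $\nabla^E$ be metric. For every $\varepsilon>0$, the operator $P^E+\varepsilon Z_F$ with APS boundary conditions is Fredholm of index $\mathrm{APS}(E)$. In particular, if $M$ is closed,*

$$
\operatorname{ind}(P^E+\varepsilon Z_F)=\int_M\hat{\mathrm A}(M)\wedge\operatorname{ch}(E).
$$

*Proof.* A polarization satisfies $X|w|^2=\mp2\varepsilon f|w|^2$ on $N^\pm$. The conditions at the breaks are $w^+=0$ over $\Sigma_0$ and $w^-=0$ over $\Sigma_1$. Each segment spends only a bounded time in the collar, since $t$ is monotone there.

Hence a segment in $N^+$ on which $w\ne0$ is infinite to the past, and $w$ is unbounded on it. A segment in $N^-$ on which $w\neq0$ is infinite to the future, and $w$ is again unbounded. For dual polarizations the roles of $N^+$ and $N^-$ are interchanged. So the problem is dichotomic, $U=L_S^+\otimes E$, and (6) is the identity. Theorem 5.1(iii) gives the index. ∎

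Passing to the adjoint, $\varepsilon<0$ together with the anti-APS conditions gives the opposite index. If every light ray runs from $\Sigma_0$ to $\Sigma_1$, the proof also works for $\varepsilon=0$ and recovers the theorem of [BS19].

### 6.2. Differential operators

An elliptic differential operator on a closed manifold of odd dimension has index zero. In Lorentzian signature the opposite parity is singled out.

**Corollary 6.2.** *Let $M$ be closed.*

*(i) If $\dim M$ is even, every dichotomic Dirac operator which is a differential operator has index zero.*

*(ii) Let $\dim M=n+1\ge3$ be odd, let $M$ be spin and let $k\in\mathbb Z$. Then the trivial bundle $E$ of rank $2^n$ carries a connection for which $P^E$ is Fredholm of index $2^{n/2}k$.*

*Proof.* (i) The map $\xi\mapsto-\xi$ interchanges $N^+$ and $N^-$ and preserves $X$ and $K$. By (5) it also preserves $\mathcal T$, because $p_0$ does not depend on $\xi$. Thus $U$ is invariant under the antipodal map of $\mathcal S$. This map has degree $(-1)^n=-1$, so the integral in Theorem 5.1(ii) vanishes.

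(ii) Let $\epsilon_1,\dots,\epsilon_{2n+1}$ be the standard basis of $\mathbb R^{2n+1}$. Let $c$ be a linear map from $\mathbb R^{2n+1}$ to the Hermitian $2^n\times2^n$ matrices with $c(v)^2=|v|^2$. The positive eigenbundle of $c$ over $S^{2n}$ has Chern character $2^{n-1}+\sigma$, where $\sigma$ generates $H^{2n}(S^{2n},\mathbb Z)$.

Over a ball in $M$, identify $\mathcal H$ isometrically with the span of $\epsilon_1,\dots,\epsilon_n$. Consider the sphere of radius $\frac12$ about $\epsilon_1$ in the span of $\epsilon_1,\epsilon_{n+1},\dots,\epsilon_{2n+1}$. It has dimension $n+1$. Let $\zeta$ be a map of degree $\pm k$ from $M$ to this sphere which equals $\frac32\epsilon_1$ outside a compact subset of the ball. Let $\psi:M\to[0,1]$ be supported in the ball and equal to $1$ on that subset. Define a matrix-valued one-form by

$$
\omega(e_0)=c(\zeta),\qquad\omega(y)=\psi\,c(y)\quad(y\in\mathcal H),
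$$

and put $\nabla^E=d+\lambda\omega$.

For unit vectors $y\in\mathcal H$, the vector $\zeta+\psi y$ never vanishes. It points in the direction $-\epsilon_1$ exactly when $\zeta=\frac12\epsilon_1$ and $y=-\epsilon_1$. So it defines a map $\mathcal S\to S^{2n}$ of degree $\pm k$.

The form $h=\omega(\dot x)$ on $K$ is therefore nondegenerate. Along polarizations,

$$
X\langle hv,v\rangle=-2\lambda|hv|^2+O(|v|^2),
$$

where the error is independent of $\lambda$. For large $\lambda$, $h$ is a Lyapunov form, and $P^E$ is dichotomic by Remark 3.5.

On each of $N^\pm$, the bundle $Y$ is the tensor product of the untwisted bundle $L^\pm$, of rank $2^{n/2-1}$, with the pullback of the positive eigenbundle of $c$. We apply Theorem 5.1(i) and Lemma 4.2. The constant term $2^{n-1}$ contributes the integral of a class pulled back from $M$, which is zero. The class $\sigma$ contributes $\pm2^{n/2-1}k$ on each of $N^\pm$. The two signs agree, because the antipodal map of $\mathcal S$ now preserves the orientation. Choosing the sign of $\deg\zeta$ suitably gives the index $2^{n/2}k$. ∎

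By Theorem 5.2, if the non-closed light rays are dense, part (i) applies to every Fredholm differential operator of Dirac type. So in even dimensions a nonlocal term such as the one in Corollary 6.1 is needed to obtain a nonzero index.

### 6.3. Boundary conditions in graph form

Finally, consider the setting of [BH18]. Thus $M$ is globally hyperbolic with Cauchy boundary, even-dimensional and spin, $\nabla^E$ is metric, and $P=P^E$. Let $B_j$ be the graph of a pseudodifferential operator $g_j:B_j^E\to(B_j^E)^\perp$ of order zero. Polarizations have constant length on segments. At the breaks they satisfy $w^+=\sigma(g_0)w^-$ over $\Sigma_0$ and $w^-=\sigma(g_1)w^+$ over $\Sigma_1$.

If $\|\sigma(g_0)\|\,\|\sigma(g_1)\|<1$, every round trip is a contraction, for dual polarizations as well. The problem is dichotomic with $U=L^+$, and its index is $\mathrm{APS}(E)$; compare [BH18, Ro25].

Suppose instead that both $g_j$ are elliptic with $\|\sigma(g_0)^{-1}\|\,\|\sigma(g_1)^{-1}\|<1$. Then every round trip is an expansion, and $U=L^-$. In Theorem 5.1(iii) we can take $E_-=E$, $F_+=V$ and $E_+=F_-=0$. Up to invertible operators and direct summands, $\Theta_1$ is $g_1$ and $\Theta_0$ is $g_0^*$. Hence

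$$
\operatorname{ind}P_B=-\mathrm{APS}(E)+\operatorname{ind}g_0+\operatorname{ind}g_1 .
$$

For a general dichotomic graph condition, some polarizations are contracted and others are expanded. The index is then computed from the virtual bundle $E_+-E_-$ determined by the dynamics, which in general differs from $E$.
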